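\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\vol}{\operatorname{vol}}

\title{Off-diagonal Ramsey numbers of triple systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Ramsey number $r_3(s,n)$ is the least $N$ for which each red-blue coloring of the triples of $N$ points has a red clique $K_s$ or a blue clique $K_n$. For fixed $s\ge4$, Conlon, Fox and Sudakov showed that $\log r_3(s,n)$ lies between constant multiples of $n\log n$ and $n^{s-2}\log n$. We close this gap when the blue clique is replaced by a complete tripartite hypergraph, proving that
$$r(K_s,K_{n,n,n})=2^{\Theta(sn\log n)}$$
uniformly for $4\le s\le n^{1/7}$. For cliques, we improve the leading constant in the exponent of their lower bound. In particular,
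$$\log_2 r_3(s,n)\ge \frac{n^3-(n-s)^3}{6n}-O(n)$$
for all $4\le s\le n$. The method behind the first result also gives the optimal dependence on the density in Nikiforov's theorem on blow-ups of triangles.
\end{abstract}

\section{Introduction}

For $3$-uniform hypergraphs $H_1$ and $H_2$, let $r(H_1,H_2)$ be the least $N$ such that each red-blue coloring of the triples of $[N]$ has a red $H_1$ or a blue $H_2$. We write $K_n$ for the complete $3$-uniform hypergraph on $n$ vertices and put $r_3(s,n)=r(K_s,K_n)$. The hypergraph $K_{n,n,n}$ has three parts of size $n$, and its edges are the triples meeting all three parts. Logarithms are natural unless a base is shown.

The classical bounds on $r_3(s,n)$ are due to Erd\H{o}s and Rado \cite{ER} and to Erd\H{o}s, Hajnal and Rado \cite{EHR}. Conlon, Fox and Sudakov \cite{CFS10} improved them to
\begin{equation}\label{old}
c\,sn\log(n/s)\le \log r_3(s,n)\le C_s\,n^{s-2}\log n,
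\end{equation}
where the lower bound holds for $4\le s\le c'n$ and the upper bound for fixed $s\ge4$. As far as we know, neither order of magnitude has been improved since. For recent related work, see \cite{BHLW,DM,MP}.

Fox and He \cite{FH} strengthened the lower bound by making both hypergraphs sparser. Let $L_t$ consist of all triples through one vertex of a $(t+1)$-element set. They proved that
\begin{equation}\label{fh}
r(L_t,K_{n,n,n})=\binom{n+t}{t}^{\Theta(n)}\qquad\text{for all }t,n\ge3.
\end{equation}
Since $K_s$ contains $L_{s-1}$, the lower bound in (\ref{old}) survives when the blue clique is replaced by $K_{n,n,n}$. Upper bounds for $r(K_s,K_{n,n,n})$ were much weaker. A theorem of Erd\H{o}s \cite{E64} gives $2^{O(n^2)}$, and Conlon, Fox and Sudakov \cite{CFS12} obtained $2^{n^{2-\epsilon(s)}}$ for a small $\epsilon(s)>0$. Our first result shows that the lower bound is the truth.

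\begin{theorem}\label{upper}
There are absolute constants $c,C>0$ such that, for $n$ sufficiently large and $4\le s\le n^{1/7}$,
$$c\,sn\log n\le\log r(K_s,K_{n,n,n})\le C\,sn\log n.$$
\end{theorem}

Thus no argument that excludes a blue clique by excluding a balanced blue tripartite subhypergraph, as those in \cite{FH,MP} do, can raise the order of the lower bound in (\ref{old}) for fixed $s$. The constant can be raised, and this is our second result.

\begin{theorem}\label{lower}
\textup{(i)} For every $\epsilon>0$ there is $K$ such that, for $s\ge4$ and $n\ge Ks$,
$$\log r_3(s,n)\ge\big(\tfrac12-\epsilon\big)(s-3)\,n\log(n/s).$$
\textup{(ii)} For all $4\le s\le n$,
$$\log_2 r_3(s,n)>\frac1n\left[\binom{n+1}{3}-\binom{n-s+3}{3}\right]-\frac{3n}{2}.$$
\end{theorem}

For fixed $s$, the estimate in \cite{CFS10} gives at most $(s-2)/24$ in place of $(s-3)/2$, whichever graph Ramsey bound is inserted into it. Part (i) is essentially an optimized combination of that argument with recent constructions of Brada\v{c} \cite{B}. For $s=\alpha n$, part (ii) gives the exponent $(1-(1-\alpha)^3-o(1))n^2/6$. A random coloring gives
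$$\Big(\max_p\min\big\{\alpha^2\log_2\tfrac1p,\ \log_2\tfrac1{1-p}\big\}+o(1)\Big)\frac{n^2}{6}\le(\alpha+o(1))\frac{n^2}{6},$$
so (ii) is stronger by a factor $2^{\Omega(n^2)}$ for every $0<\alpha<1$. At $\alpha=1/2$, for example, the coefficient of $n^2$ rises from about $0.078$ to $7/48>0.145$.

We stress that we do not improve the order of either side of (\ref{old}) for cliques. The sharp result is for $K_{n,n,n}$, and the gain for $K_n$ is a constant factor in the exponent.

The proof of Theorem \ref{upper} needs large blow-ups of triangles in sparse graphs. Nikiforov \cite{N} showed that an $N$-vertex graph with $\gamma N^3$ triangles contains a complete tripartite graph with parts of size $c(\gamma)\log N$. Random graphs show that $c(\gamma)=O(1/\log(1/\gamma))$. The analogous bound was shown to be sharp for blow-ups of triangle-free graphs by Gir\~ao, Hunter and Wigderson \cite{GHW}. For triangles, the best lower bound we know of is $c(\gamma)\ge\gamma^{1/2+o(1)}$, due to Fox, Wigderson and Zhou \cite{FWZ}. We obtain the correct order.

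\begin{theorem}\label{blowup}
If a graph on $N$ vertices has at least $\gamma N^3$ triangles and $\log N\ge10^4\log^2(1/\gamma)$, then it contains a complete tripartite graph with parts of size at least $\log N/(1000\log(1/\gamma))$.
\end{theorem}

Section 2 contains the proof of Theorem \ref{upper}, and Section 3 that of Theorem \ref{lower}. In Section 4 we prove Theorem \ref{blowup}, give an application to induced subhypergraphs and discuss what is left open. No effort is made to optimize the numerical constants in Sections 2 and 4.

\section{An upper bound for $r(K_s,K_{n,n,n})$}

The lower bound in Theorem \ref{upper} follows from (\ref{fh}), so only the upper bound needs proof. We begin with an outline.

As in \cite{CFS12}, a coloring with no red $K_s$ has a tripartite graph with fairly many triangles, almost all of them blue. Call its parts $A,B,C$. We select $n$ vertices of $A$, one at a time as in \cite{FWZ}, shrinking $B$ and $C$ to neighborhoods as we go. The difficulty is that the triangle density may drop by a constant factor at each step, whereas we can afford only a factor $1-O(s\log n/n)$.

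To avoid this, we first pass to subsets that maximize the triangle density, with a small penalty for their size. We then weight each edge by the number of triangles through it. The three weighted graphs have no dense spots, although the original graphs may have many. A positivity argument of Kelley and Meka \cite{KM}, in the matrix form of Kelley, Lovett and Meka \cite{KLM}, now shows that some weighted neighborhood keeps nearly all of the density. A separate argument ensures that the weights do not favor the red triangles.

All expectations and $L^p$ norms are with respect to uniform measures, and we identify graphs with their indicator functions. The \emph{measure} of a rectangle $X'\times Z'\subseteq X\times Z$ is $|X'||Z'|/(|X||Z|)$. Rectangles are always nonempty. Throughout, $\ell\ge2$ is an even integer. We use the following form of the K\H{o}v\'ari--S\'os--Tur\'an theorem \cite{KST}: a bipartite graph of density at least $\theta$ whose parts have size at least $n(2/\theta)^n$ contains $K_{n,n}$.

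\subsection{Spread functions}

Let $0<\lambda<1$. Suppose that a function on $X\times Z$ has mean $1$ and has average at most $\sigma^{-\lambda}$ on every rectangle of measure $\sigma$. Then
\begin{equation}\label{row}
\text{each of its rows and columns has average at least }1-\lambda.
\end{equation}
Indeed, deleting a row with average $d$ and measure $x<1$ shows that $1-xd\le(1-x)^{1-\lambda}\le1-(1-\lambda)x$.

For $0<\delta\le1/100$, call $u:X\times Z\to[0,e^\ell]$ \emph{$\delta$-spread} if
\begin{itemize}
\item $\E_z u(x,z)\ge1-\delta$ for every $x\in X$, and
\item $u$ has average at most $e^\delta\sigma^{-\delta/\ell}$ on every rectangle of measure $\sigma$.
\end{itemize}
The next lemma is a version of the Kelley--Meka argument. What matters for us is that its error is linear in $\delta$, with no logarithmic loss.

\begin{lemma}\label{km}
Let $u$ on $X\times Z$ and $v$ on $Y\times Z$ be $\delta$-spread, and let $M(x,y)=\E_z u(x,z)v(y,z)$. Then $\|(1-M)_+\|_\ell\le18\delta$ and $\E M\le1+19\delta$.
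\end{lemma}

\begin{proof}
Put $\lambda=\delta/\ell$, $u_x=u(x,\cdot)$ and $d(x)=\E_z u(x,z)$, and write $\langle\cdot,\cdot\rangle$ for the average over $Z$ of a product. Fix $x'$, and let $z_\tau$ be the proportion of $z$ with $u(x',z)>\tau$. Split $u_{x'}$ into its level sets. If $X'$ is a $\sigma$-fraction of $X$, then spreadness and H\"older's inequality give
$$\E_{x\in X'}\langle u_x,u_{x'}\rangle\le e^\delta\sigma^{-\lambda}\int_0^{e^\ell}z_\tau^{1-\lambda}\,d\tau\le e^{2\delta}\sigma^{-\lambda}d(x')^{1-\lambda}.$$
Hence, for $t\ge0$, at most an $e^{-t}$-fraction of $x$ have $\langle u_x,u_{x'}\rangle>e^{2\delta+\lambda t}d(x')^{1-\lambda}$. Likewise, at most an $e^{-t}$-fraction of $x'$ have $d(x')>e^{\delta+\lambda t}$. So for independent uniform $x,x'$ we have
$$\langle u_x,u_{x'}\rangle\le e^{3\delta+2\lambda\xi},$$
where $\xi\ge0$ is a random variable with $\PP(\xi>t)\le2e^{-t}$.

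Let $Q=\langle u_x-1,u_{x'}-1\rangle$. As $d\ge1-\delta$,
$$Q\le\langle u_x,u_{x'}\rangle-1+2\delta\le2\delta+(3\delta+2\lambda\xi)e^{3\delta+2\lambda\xi}.$$
Take $r=\ell+1\le3\ell/2$. The tail bound gives $\|\xi\|_{2r}\le2r$ and $\|e^{3\delta+2\lambda\xi}\|_{2r}\le1.1$. Therefore $\|Q_+\|_r\le2\delta+1.1\cdot9\delta\le12\delta$. On the other hand,
$$\E Q^r=\E_{z_1,\dots,z_r}\Big(\E_x\prod_{i=1}^r(u(x,z_i)-1)\Big)^2\ge0.$$
Since $r$ is odd, this says that $\E Q_-^r\le\E Q_+^r$. Thus $\|Q\|_\ell\le\|Q\|_r\le2^{1/r}\cdot12\delta\le16\delta$. The same holds for the quantity $Q'$ defined from $v$.

Let $D(x,y)=\langle u_x-1,v_y-1\rangle$. Expanding the $\ell$-th power in the same way and applying the Cauchy--Schwarz inequality in $z_1,\dots,z_\ell$, we get
$$\E D^\ell\le(\E Q^\ell\cdot\E Q'^{\,\ell})^{1/2}\le(16\delta)^\ell.$$
Both conclusions follow from the identity $M=D+\E_zu_x+\E_zv_y-1$.
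\end{proof}

\subsection{Adding one vertex}

Fix a red-blue coloring of the triples of $[N]$. A \emph{triad} $T=(A,B,C,G,H,F)$ consists of disjoint nonempty sets $A,B,C\subseteq[N]$ and graphs $G\subseteq A\times B$, $H\subseteq A\times C$ and $F\subseteq B\times C$. A \emph{subtriad} is obtained by deleting vertices and edges. Given $\Lambda\ge1$, let $\omega$ equal $1$ on blue triples and $-\Lambda$ on red ones. Define the \emph{weight} and \emph{volume} of $T$ by
$$w_\Lambda(T)=\E_{a,b,c}\,G(a,b)H(a,c)F(b,c)\,\omega(a,b,c),\qquad \vol(T)=\frac{|A||B||C|}{N^3}.$$
Both are at most $1$. We drop the subscript $\Lambda$ when it is clear. Call $T$ \emph{$\lambda$-maximal} if none of its subtriads has a larger value of $w\cdot\vol^\lambda$.

When $w(T)>0$, the \emph{marginals} of $T$ are
$$g(a,b)=\frac{\E_c\,GHF\omega}{w(T)},\qquad h(a,c)=\frac{\E_b\,GHF\omega}{w(T)},\qquad f(b,c)=\frac{\E_a\,GHF\omega}{w(T)}.$$
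They have mean $1$, are at most $1/w(T)$, and vanish off $G$, $H$ and $F$ respectively. Put
$$\kappa(T)=\E_{a,b,c}\,g(a,b)h(a,c)f(b,c)\,\mathbf 1[abc\text{ is red}].$$

\begin{lemma}\label{step}
Let $T$ be $\lambda$-maximal with $w(T)\ge e^{-\ell}$. Suppose that $\delta=\lambda\ell\le1/100$ and $72\delta+\kappa(T)<1$, and let $S$ be a set of at most $\delta e^{-3\ell}|A|$ vertices. Then there are $a\in A\setminus S$ and a subtriad $T'=(A,B',C',G',H',F')$ such that $a$ is adjacent in $T$ to all of $B'\cup C'$, the triple $abc$ is blue for every $bc\in F'$, and
$$w(T')\vol(T')^\lambda\ge(1-72\delta-\kappa(T))\,w(T)\vol(T)^\lambda.$$
\end{lemma}

\begin{proof}
The marginals are nonnegative, since deleting an edge with a negative marginal would increase the weight. Restricting $A\times B$ to a rectangle of measure $\sigma$ multiplies the volume by $\sigma$ and the weight by the average of $g$ on the rectangle. By maximality, this average is at most $\sigma^{-\lambda}$. The same applies to $h$. By (\ref{row}), $g$ and $h$ are therefore $\delta$-spread as functions on $B\times A$ and $C\times A$.

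Let $M(b,c)=\E_a\,g(a,b)h(a,c)$. Since $0\le f\le e^\ell$ and $\E f=1$, we have $\|f\|_{\ell/(\ell-1)}\le e$. Lemma \ref{km} and H\"older's inequality give
$$\E fM\ge1-18e\delta\ge1-50\delta.$$

For $a\in A\setminus S$ and $\tau,\tau'\in[0,e^\ell]$, set $B'=\{b:g(a,b)>\tau\}$ and $C'=\{c:h(a,c)>\tau'\}$. Let $\sigma=|B'||C'|/(|B||C|)$ and
$$m=\E_{b,c}\,f(b,c)\,\mathbf 1[b\in B',\ c\in C',\ abc\text{ is blue}].$$
Integrate over $(a,\tau,\tau')$, giving each $a$ mass $1/|A|$ and using Lebesgue measure for $\tau$ and $\tau'$. The vertices of $S$ contribute at most $\delta$ to $\E fM$, so
$$\int m\ge1-51\delta-\kappa(T).$$
Also $\int\sigma\le\E M\le1+19\delta$, and the total mass is at most $e^{2\ell}$. H\"older's inequality gives $\int\sigma^{1-\lambda}\le e^{2\delta}(1+19\delta)$. Hence some choice of $(a,\tau,\tau')$ has $\sigma>0$ and $m\ge(1-72\delta-\kappa(T))\sigma^{1-\lambda}$.

Restrict $T$ to $A,B',C'$ and delete the edges of $F$ that form a red triple with $a$. The resulting triad has weight $w(T)m/\sigma$ and volume $\sigma\vol(T)$, as required.
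\end{proof}

\subsection{Controlling the red triangles}

Positive weight implies that few triangles are red, but this alone does not make $\kappa$ small, because the product $ghf$ might be concentrated on them. We rule this out by finding a subtriad in which the product of the three edge densities is not much larger than the weight. The following decomposition, and the way it is applied twice, are adapted from Abboud, Fischer, Kelley, Lovett and Meka \cite{AFKLM}.

\begin{lemma}\label{dec}
Let $T$ be a triad with $w(T)\ge2e^{-\ell}$ and let $0<\mu<1$. There are a rectangle $A'\times B'\subseteq A\times B$ of measure at least $e^{-\ell/\mu}$ and a subgraph $G'\subseteq G$ on it, of density $\alpha\ge e^{-\ell}$, with the following properties. The graph $G'$ has density at most $\alpha\sigma^{-\mu}$ on every rectangle of measure $\sigma$ in $A'\times B'$, and the subtriad on $A',B',C$ given by $G',H,F$ has weight at least $w(T)/(4\ell)$.
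\end{lemma}

\begin{proof}
We remove pieces from $G$ as long as the remaining graph has density $\theta_i\ge e^{-\ell}$. At step $i$, choose a rectangle maximizing $\alpha_i\sigma_i^\mu$, where $\sigma_i$ is its measure and $\alpha_i$ is the density of the remaining graph on it. Remove the edges in this rectangle. Since $\alpha_i\sigma_i^\mu\ge\theta_i$, each piece satisfies all the requirements except possibly the one on its weight.

We have $\sigma_i\le(\theta_i-\theta_{i+1})/\theta_i\le\log(\theta_i/\theta_{i+1})$. Treating the last piece separately, we get $\sum_i\sigma_i\le\ell+1\le2\ell$. If $w_i$ is the weight of the subtriad given by piece $i$, then $w(T)\le e^{-\ell}+\sum_i\sigma_iw_i$. So some $w_i$ is at least $w(T)/(4\ell)$.
\end{proof}

For the rest of this section, $n$ is sufficiently large, $4\le s\le n^{1/7}$, and
$$2000\,s\log n\le\ell\le2001\,s\log n,\qquad\lambda=10^{-6}/n.$$
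Note that $\ell^6\le n$. We call a set \emph{large} if it has at least $n(2e^\ell)^n$ elements.

\begin{lemma}\label{basin}
Let $\Lambda\ge2$ and $\Lambda'=(1-1/\ell)\Lambda$. Let $T_0$ be a triad with large parts which is $\lambda$-maximal for $\Lambda$ and has $W=w_\Lambda(T_0)\ge e^{-\ell/4}$. Write $\sigma(T)=\vol(T)/\vol(T_0)$, and suppose that
\begin{equation}\label{her}
w_{\Lambda'}(T)\le nW\sigma(T)^{-\lambda}\quad\text{for every subtriad $T$ of $T_0$.}
\end{equation}
Then there are a subtriad $T_1$ and numbers $\alpha,\beta,\phi\ge e^{-\ell}$ such that
$$\sigma(T_1)\ge e^{-2\ell^6},\qquad w_{\Lambda'}(T_1)\ge W/n,\qquad\alpha\beta\phi\le n^2W,$$
and the three graphs of $T_1$ have density at most $n^2\alpha\sigma^{-\lambda}$, $n^2\beta\sigma^{-\lambda}$ and $n^2\phi\sigma^{-\lambda}$, respectively, on every rectangle of measure $\sigma$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{dec} to $G$ with $\mu=\ell^{-5}$, obtaining $G'$ on $A_1\times B_1$ with density $\alpha$. Then apply it to the graph $H$ of the resulting triad, with $1/(300\ell)$ in place of $\mu$, obtaining $H'$ on $A_2\times C_2$ with density $\beta$. The triad on $A_2,B_1,C_2$ has $\Lambda$-weight at least $W/(16\ell^2)$, and $|A_2|\ge e^{-300\ell^2}|A_1|$.

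\emph{Restoring the degrees.} Put $\eta=e^{300/\ell^3}-1$. On a rectangle of measure $\sigma$ in $A_2\times B_1$, the graph $G'$ has density at most $(1+\eta)\alpha\sigma^{-\mu}$. By (\ref{row}), applied to the vertices of $A_1$, its density on $A_2\times B_1$ is at least $(1-\mu)\alpha$. Let $B^-$ be the set of $b\in B_1$ with fewer than $(1-\frac1{300})\alpha|A_2|$ neighbors in $A_2$, and let $x=|B^-|/|B_1|$. Then
$$1-\mu\le\Big(1-\frac1{300}\Big)x+(1+\eta)(1-x)^{1-\mu}\le1-\frac{x}{300}+\mu+\eta,$$
so $x=O(\ell^{-3})$.

Enlarge $B^-$ to a set $B^*\subseteq B_1$ of size $\Theta(\ell^{-3})|B_1|$. Consider the subtriad on $A_2,B^*,C_2$ which keeps only those edges of $F$ that meet $B^-$. Its relative volume is at least $e^{-2\ell^6}$, so by maximality its $\Lambda$-weight is at most $2W$. Hence $B^-$ contributes only $O(W/\ell^3)$ to the weight of the triad on $A_2,B_1,C_2$. With $B_2=B_1\setminus B^-$, the triad on $A_2,B_2,C_2$ therefore has $\Lambda$-weight at least $W/(32\ell^2)$. Its relative volume is at least $e^{-2\ell^6}$.

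\emph{Choosing $F$.} The functions $G'/\alpha$ on $B_2\times A_2$ and $H'/\beta$ on $C_2\times A_2$ are now $\frac1{300}$-spread. By Lemma \ref{km} and Markov's inequality, the proportion of pairs $bc$ with fewer than $\alpha\beta|A_2|/2$ common neighbors is at most $(36/300)^\ell\le e^{-2\ell}$. Delete these pairs from $F$, along with all pairs whose contribution to the $\Lambda$-weight is negative. Let $\phi$ be the density of the remaining graph $F'$. The $\Lambda$-weight is still at least $W/(64\ell^2)$, and so $\phi\ge e^{-\ell}$.

Each edge of $F'$ lies in at least $\Lambda$ times as many blue triangles as red ones. The $\Lambda'$-weight $W'$ of the current triad thus satisfies
$$W'\ge\frac{\alpha\beta\phi}{4\ell}\qquad\text{and}\qquad W'\ge\frac{W}{64\ell^2}.$$
By (\ref{her}) we have $W'\le2nW$, whence $\alpha\beta\phi\le n^2W$.

\emph{Pruning.} From now on $\omega$ is defined using $\Lambda'$. Repeatedly delete an edge of $G'$, $H'$ or $F'$ if the average of $G'H'F'\omega$ over the third vertex is less than $W'/(12\alpha)$, $W'/(12\beta)$ or $W'/(12\phi)$, respectively. The three densities were at most $2\alpha$, $\beta$ and $\phi$, so the total loss of weight is at most $W'/3$. The resulting triad $T_1$ has weight at least $W/n$.

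Suppose that its first graph has density $d$ on a rectangle $A'\times B'$ of measure $\sigma$. Then the subtriad on $A',B',C_2$ has weight at least $dW'/(12\alpha)$. By (\ref{her}), this weight is at most $2nW\sigma^{-\lambda}$. Therefore $d\le1536\,\ell^2n\alpha\sigma^{-\lambda}\le n^2\alpha\sigma^{-\lambda}$. The other two graphs are treated in the same way.
\end{proof}

\begin{lemma}\label{phase}
Under the hypotheses of Lemma \ref{basin}, suppose also that $\Lambda'\ge n^{99}$ and that every subtriad $T$ of $T_0$ with $\sigma(T)^\lambda\ge n^{-4}$ has large parts. Let $S$ be a set of at most $n$ vertices. Then there are $\lceil n/s\rceil$ vertices of $A\setminus S$ and a subtriad $T$ with $w_{\Lambda'}(T)\sigma(T)^\lambda\ge W/n^3$ such that each of these vertices forms a blue triple with each edge of the graph $F$ of $T$.
\end{lemma}

\begin{proof}
All weights in this proof use $\Lambda'$. Put $\delta=2\lambda\ell$, so that $\delta\ge1/n$. Starting from $T_1$, we repeat the following $\lceil n/s\rceil$ times: pass to a $2\lambda$-maximal subtriad, and apply Lemma \ref{step} to obtain a vertex outside $S$ that has not been chosen before.

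We claim that each triad $T$ to which Lemma \ref{step} is applied satisfies its hypotheses, with $\kappa(T)\le\delta$. Given this, each step multiplies $w\sigma^{2\lambda}$ by at least $1-73\delta\ge e^{-80\delta}$. Since $80\delta\lceil n/s\rceil\le\log n$, we then have
\begin{equation}\label{inv}
w(T)\sigma(T)^{2\lambda}\ge W/n^3
\end{equation}
throughout, which proves the lemma.

To prove the claim, we may assume by induction that $T$ satisfies (\ref{inv}). Then $w(T)\ge W/n^3\ge e^{-\ell}$. Combining (\ref{inv}) with (\ref{her}) gives $\sigma(T)^\lambda\ge n^{-4}$. So the parts of $T$ are large, and the at most $2n$ vertices to be avoided cause no problem.

It remains to bound $\kappa(T)$. Put $\alpha_*=n^7\alpha$, $\beta_*=n^7\beta$ and $\phi_*=n^7\phi$. By Lemma \ref{basin}, the graphs $G,H,F$ of $T$ have density at most $\alpha_*,\beta_*,\phi_*$ on all rectangles of measure at least $e^{-8\ell}$ in the parts of $T$. Moreover,
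$$\alpha_*\beta_*\phi_*\le n^{23}W\le n^{26}w(T).$$

Call a pair $ab$ \emph{heavy} if $\E_cH(a,c)F(b,c)>\beta_*\phi_*$. At most an $e^{-4\ell}$-fraction of the vertices $a$ have more than $\beta_*|C|$ neighbors in $C$. Consider any other $a$. If it has fewer than $e^{-4\ell}|C|$ neighbors in $C$, then it lies in no heavy pair. Otherwise, at most an $e^{-4\ell}$-fraction of the vertices $b$ have density more than $\phi_*$ to its neighborhood. So at most a $2e^{-4\ell}$-fraction of the pairs $ab$ are heavy. The same holds for heavy pairs $ac$ and $bc$, defined by symmetry.

It follows that the triangle density of $T$ is at most $2\alpha_*\beta_*\phi_*$. As $w(T)>0$, the density of red triangles is at most $2\alpha_*\beta_*\phi_*/\Lambda'$. On a triangle with no heavy pair we have $ghf\le(\alpha_*\beta_*\phi_*)^2/w(T)^3$, and we always have $ghf\le e^{3\ell}$. Therefore
$$\kappa(T)\le6e^{-\ell}+\frac{2}{\Lambda'}\Big(\frac{\alpha_*\beta_*\phi_*}{w(T)}\Big)^3\le6e^{-\ell}+\frac{2n^{78}}{\Lambda'}\le\delta.\qedhere$$
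\end{proof}

\subsection{Completing the proof}

The next lemma is the only place where the absence of a red clique is used. It is a variant of the tri-density lemma of \cite{CFS12}. The extremal choice in its proof makes the logarithm of the weight linear in $s$.

\begin{lemma}\label{start}
If $N\ge2s$ and there is no red $K_s$, then for $\Lambda=n^{100}$ some triad $T$ has $w_\Lambda(T)\vol(T)^\lambda\ge n^{-400s}$.
\end{lemma}

\begin{proof}
Take disjoint sets $V_1,\dots,V_s$ of size $\lfloor N/s\rfloor$ and independent uniform vertices $x_i\in V_i$. For a family $\mathcal E$ of triples of $[s]$, let $P(\mathcal E)$ be the probability that $x_ix_jx_k$ is red for all $ijk\in\mathcal E$. Put $\rho=1/(2\Lambda+2)$, and choose $\mathcal E$ to maximize $P(\mathcal E)\rho^{-|\mathcal E|}$. Comparison with the empty family shows that $P(\mathcal E)>0$. So some triple $e$ is not in $\mathcal E$, say $e=\{1,2,3\}$.

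Let $\mathcal E_i$ consist of the triples of $\mathcal E$ that meet $e$ in $i$ points. Then $|\mathcal E_2|\le3s$ and $|\mathcal E_1|+|\mathcal E_2|\le2s^2$. By maximality,
$$P(\mathcal E\cup\{e\})\le\rho P(\mathcal E),\quad P(\mathcal E_0\cup\mathcal E_1)\le\rho^{-3s}P(\mathcal E),\quad P(\mathcal E_0)\le\rho^{-2s^2}P(\mathcal E).$$

Fix $x_4,\dots,x_s$, and let $I$ indicate that all triples of $\mathcal E_0$ are red. The conditions from $\mathcal E_1$ confine $(x_1,x_2,x_3)$ to a product set $A\times B\times C$, of measure $U$ say. The conditions from $\mathcal E_2$ define three graphs on it. Let $w$ be the weight of this triad, with $w=0$ if $U=0$. Averaging over $x_4,\dots,x_s$, we have
$$\E\,IUw=P(\mathcal E)-(\Lambda+1)P(\mathcal E\cup\{e\})\ge P(\mathcal E)/2,$$
while $\E\,IU=P(\mathcal E_0\cup\mathcal E_1)$ and $\E\,I=P(\mathcal E_0)$. Hence some choice of $x_4,\dots,x_s$ gives $Uw>(\rho^{3s}U+\rho^{2s^2})/5$. This triad has weight at least $\rho^{3s}/5$ and volume at least $(2s)^{-3}\rho^{2s^2}/5$, which suffices.
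\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Let $N\ge\exp(Csn\log n)$ with $C$ a sufficiently large constant, and suppose that there is no red $K_s$. Each part of a triad $T$ has at least $\vol(T)N$ vertices. So every triad with $\vol(T)^\lambda\ge n^{-410s}$ has large parts.

We maintain a number $\Lambda$, a triad $T$, and a set $S$ of vertices outside $B\cup C$, each of which forms a blue triple with every edge of $F$. Put $\Phi=w_\Lambda(T)\vol(T)^\lambda\le1$. Initially $\Lambda=n^{100}$, the set $S$ is empty, and $T$ comes from Lemma \ref{start}.

While $|S|<n$, we perform the following round. Pass to a $\lambda$-maximal subtriad $T_0$, and let $\Lambda'=(1-1/\ell)\Lambda$.
\begin{itemize}
\item If (\ref{her}) fails, replace $T$ by a subtriad violating it and replace $\Lambda$ by $\Lambda'$. This multiplies $\Phi$ by at least $n$.
\item If (\ref{her}) holds, apply Lemma \ref{phase}, add the new vertices to $S$, and replace $T$ and $\Lambda$ by the new triad and $\Lambda'$. This multiplies $\Phi$ by at least $n^{-3}$.
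\end{itemize}
There are at most $s$ rounds of the second kind. So $\Phi\ge n^{-403s}$ at all times, and there are at most $403s$ rounds of the first kind. In particular, there are at most $\ell/2$ rounds in all, and $\Lambda'$ stays above $n^{99}$. The bound on $\Phi$ also gives $w_\Lambda(T_0)\ge e^{-\ell/4}$ and $\vol(T_0)^\lambda\ge n^{-403s}$. Thus the hypotheses of Lemma \ref{phase} hold whenever it is used.

At the end, $|S|\ge n$, the sets $B$ and $C$ are large, and $F$ has density at least $w_\Lambda(T)\ge e^{-\ell}$. So $F$ contains a $K_{n,n}$. Together with $n$ vertices of $S$, this gives a blue $K_{n,n,n}$.
\end{proof}

\section{A lower bound construction}

To prove Theorem \ref{lower}, we follow \cite{CFS10} in giving each pair a random label and coloring a triple according to the two labels at its first vertex. We use two changes. Instead of the independence number of the graph of labels, we use the probability that a random sequence of labels is independent, as in work on multicolor Ramsey numbers \cite{CF,S}. We also draw the labels from the algebraic digraphs used by Brada\v{c} \cite{B}.

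\begin{lemma}\label{transfer}
Let $\to$ be a relation on a finite set $\Omega$. Suppose that no sequence $\omega_1,\dots,\omega_{s-1}$, with repetitions allowed, has $\omega_i\to\omega_j$ for all $i<j$. Let $p_k$ be the probability that $k$ independent uniform elements have $\omega_i\not\to\omega_j$ for all $i<j$. Then
$$r_3(s,n)>(p_1p_2\cdots p_{n-1})^{-1/n}.$$
\end{lemma}

\begin{proof}
Let $N$ be the integer part of the right-hand side, and give each pair $xy$ in $[N]$ an independent uniform label $\omega(xy)$. Color $x<y<z$ red if $\omega(xy)\to\omega(xz)$, and blue otherwise. The labels at the first vertex of a red $K_s$ would form a forbidden sequence. Triples with different first vertices use disjoint sets of labels, so a given $n$-set is blue with probability $p_1\cdots p_{n-1}$. The expected number of blue $n$-sets is therefore less than $1$.
\end{proof}

For a prime $q$ and $d=s-2$, let
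$$\Omega_q=\{(a,b)\in\mathbb F_q^d\times\mathbb F_q^d:\ a\cdot b\ne0\},$$
and write $(a,b)\to(a',b')$ if $a\cdot b'=0$. A forbidden sequence would make the $(d+1)\times(d+1)$ matrix $(a_i\cdot b_j)$ triangular with nonzero diagonal. This is impossible, since its rank is at most $d$. Note also that $|\Omega_q|\ge q^{2d}/4$.

\begin{proof}[Proof of Theorem \ref{lower}\textup{(ii)}]
Take $q=2$. Then $p_k$ is at most $4^k$ times the probability that independent uniform vectors $a_1,b_1,\dots,a_k,b_k$ satisfy $a_i\cdot b_j=1$ for all $i\le j$. Let $r_j$ be the rank of $a_1,\dots,a_j$, with $r_0=0$. Given the $a_i$, the vector $b_j$ satisfies its conditions with probability at most $2^{-r_j}$.

Fix the set $J$ of indices $j$ with $r_j>r_{j-1}$, noting that $|J|\le d$. This determines all the $r_j$. The probability that the ranks follow this pattern is at most $\prod_{j\notin J}2^{r_j-d}$. The contribution of $J$ is thus at most $2^{-x}$, where
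$$x=\sum_{j\in J}r_j+d(k-|J|)\ge\sum_{j=1}^k\min(j,d).$$
Summing over $J$ gives $\log_2(1/p_k)\ge\sum_{j\le k}\min(j,d)-3k$. Since
$$\sum_{k=1}^{n-1}\sum_{j=1}^k\min(j,d)=\binom{n+1}3-\binom{n+1-d}3,$$
the result follows from Lemma \ref{transfer}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}\textup{(i)}]
First let $s\ge5$. Choose a prime $q$ within a factor of two of $(n/s)/\log^2(n/s)$. We bound $p_k$ by an argument of Alon and R\"odl \cite{AR}, also used in \cite{B}.

Reveal the labels $(a_j,b_j)$ in order. Let $B_j$ be the set of nonzero vectors orthogonal to none of $a_1,\dots,a_{j-1}$. In an independent sequence, $b_j\in B_j$ for every $j$. Call $j$ \emph{slow} if $a_j$ is orthogonal to fewer than $|B_j|/(2q)$ vectors of $B_j$. Every other index shrinks $B_j$ by a factor $1-1/(2q)$. So an independent sequence has at most $m=2qd\log q+1$ indices that are not slow.

For a uniform vector $a$, the number of vectors of $B_j$ orthogonal to $a$ has mean $|B_j|/q$. Its variance is at most $|B_j|$, because nonparallel vectors give independent events. By Chebyshev's inequality, the conditional probability that $j$ is slow and $b_j\in B_j$ is at most
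$$4\cdot\frac{4q^2}{|B_j|}\cdot\frac{|B_j|}{q^d}=16q^{2-d}.$$
Consequently $p_k\le2^k(16q^{2-d})^{k-m}$. As $n/s\to\infty$, we have $m=o(n)$ and $\log q\sim\log(n/s)$, uniformly in $s$. Lemma \ref{transfer} gives
$$\log r_3(s,n)\ge\big(\tfrac12-o(1)\big)(s-4)\,n\log(n/s).$$
This proves (i) for all $s$ above some $s_0(\epsilon)$.

For each of the finitely many remaining $s$, we use Brada\v{c}'s theorem \cite{B}: for fixed $s\ge4$, there is a graph on $R=t^{s-2-o(1)}$ vertices with no clique of size $s-1$ and no independent set of size $t$. Take $t=\lfloor n/\log^2n\rfloor$, and let $\to$ be adjacency in this graph. An independent sequence takes fewer than $t$ values, so $p_k\le R^t(t/R)^k$. Here $t\log R=o(n)$ and $\log(R/t)=(s-3-o(1))\log n$. Lemma \ref{transfer} completes the proof.
\end{proof}

\section{Odds and ends}

\subsection{Blow-ups of triangles}

When no triple is red, $\kappa$ vanishes and Lemma \ref{step} can be iterated directly.

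\begin{proof}[Proof of Theorem \ref{blowup}]
Let $A,B,C$ be three disjoint copies of the vertex set, joined according to the graph, and regard all triples as blue. We normalize the volume so that this triad has volume $1$. Its weight is at least $\gamma$, and $\gamma<1/6$. Choose an even $\ell$ between $2\log(1/\gamma)$ and $4\log(1/\gamma)$, and put
$$t=\Big\lceil\frac{\log N}{1000\log(1/\gamma)}\Big\rceil,\qquad\lambda=\frac1{200t}.$$
Then $t\ge\ell$, so $\delta=\lambda\ell\le1/200$. Also $\log N\ge210t\ell$.

Repeat $t$ times the operation of passing to a $\lambda$-maximal subtriad and applying Lemma \ref{step} to find a new vertex. Each step multiplies $w\cdot\vol^\lambda$ by at least $1-72\delta\ge e^{-100\delta}$. This quantity therefore never falls below $\gamma e^{-\ell/2}\ge e^{-\ell}$. So the weight stays at least $e^{-\ell}$, and every part has at least $e^{-200t\ell}N\ge e^{10t\ell}$ vertices, which justifies each application of the lemma.

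At the end we have $t$ vertices adjacent to all of $B\cup C$, and $F$ has density at least $e^{-\ell}$. Hence $F$ contains a $K_{t,t}$. Copies of the same vertex are not adjacent, so the $3t$ vertices obtained are distinct in the original graph.
\end{proof}

\subsection{Forbidden induced subhypergraphs}

Conlon, Fox and Sudakov \cite{CFS12} proved that a $3$-uniform hypergraph on $N$ vertices with no induced copy of a fixed hypergraph $H_0$ has a complete or empty tripartite subhypergraph with parts of size $c(\log N)^{1/2+\epsilon(H_0)}$. We can raise the exponent to $1-o(1)$ for every $H_0$.

\begin{corollary}
For every $3$-uniform hypergraph $H_0$ there is $c>0$ such that, for $N$ large, every $3$-uniform hypergraph on $N$ vertices with no induced copy of $H_0$ has a complete or empty tripartite subhypergraph with parts of size at least $c\log N/\log\log N$.
\end{corollary}

\begin{proof}
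By adding vertices, we may assume that $H_0$ has vertex set $[s]$ with $s\ge4$. In the proof of Lemma \ref{start}, let $P(\mathcal E)$ instead be the probability that $x_ix_jx_k$ is an edge exactly when $ijk$ is an edge of $H_0$, for all $ijk\in\mathcal E$. Once $e$ has been chosen, call a triple red if it has the same status, edge or non-edge, as $e$ has in $H_0$. The rest of Section 2 is unchanged.
\end{proof}

\subsection{Cliques}

The main question is whether the lower bound in (\ref{old}) is sharp for cliques as well, that is, whether $\log r_3(s,n)=O_s(n\log n)$. Our proof says nothing about the triples with two or three vertices in the same part, and we have not been able to control them.

On the diagonal, Theorem \ref{lower}(ii) recovers the exponent $n^2/6$ of the random coloring but does not exceed it. It does show that for $s=(1-\epsilon)n$ one loses only $(\epsilon^3+o(1))n^2/6$ from this exponent. By Lemma \ref{transfer}, to beat the random bound it would suffice to find a fixed $\eta>0$ and relations as in that lemma, with $s=n$, for which $\sum_{k<n}\log_2(1/p_k)\ge(1/6+\eta)n^3$.

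\begin{thebibliography}{99}

\bibitem{AFKLM} A. Abboud, N. Fischer, Z. Kelley, S. Lovett and R. Meka, New graph decompositions and combinatorial Boolean matrix multiplication algorithms, \emph{Proc. 56th ACM STOC} (2024).

\bibitem{AR} N. Alon and V. R\"odl, Sharp bounds for some multicolor Ramsey numbers, \emph{Combinatorica} \textbf{25} (2005), 125--141.

\bibitem{BHLW} H. Bai, X. Hu, K. Liu and G. Wang, Hypergraph Ramsey numbers via oriented palette constructions, arXiv:2611.30248.

\bibitem{B} D. Brada\v{c}, Off-diagonal Ramsey numbers, arXiv:2605.28793.

\bibitem{CF} D. Conlon and A. Ferber, Lower bounds for multicolor Ramsey numbers, \emph{Adv. Math.} \textbf{378} (2021), 107528.

\bibitem{CFS10} D. Conlon, J. Fox and B. Sudakov, Hypergraph Ramsey numbers, \emph{J. Amer. Math. Soc.} \textbf{23} (2010), 247--266.

\bibitem{CFS12} D. Conlon, J. Fox and B. Sudakov, Erd\H{o}s--Hajnal-type theorems in hypergraphs, \emph{J. Combin. Theory Ser. B} \textbf{102} (2012), 1142--1154.

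\bibitem{DM} D. Dob\'ak and E. Mulrenin, Recursive upper bounds for the vertex online Ramsey game with applications to hypergraph Ramsey numbers, arXiv:2605.16607.

\bibitem{E64} P. Erd\H{o}s, On extremal problems of graphs and generalized graphs, \emph{Israel J. Math.} \textbf{2} (1964), 183--190.

\bibitem{EHR} P. Erd\H{o}s, A. Hajnal and R. Rado, Partition relations for cardinal numbers, \emph{Acta Math. Acad. Sci. Hungar.} \textbf{16} (1965), 93--196.

\bibitem{ER} P. Erd\H{o}s and R. Rado, Combinatorial theorems on classifications of subsets of a given set, \emph{Proc. London Math. Soc.} (3) \textbf{2} (1952), 417--439.

\bibitem{FH} J. Fox and X. He, Independent sets in hypergraphs with a forbidden link, \emph{Proc. London Math. Soc.} \textbf{123} (2021), 384--409.

\bibitem{FWZ} J. Fox, Y. Wigderson and Y. Zhou, Finding blowups one vertex at a time, arXiv:2605.23301.

\bibitem{GHW} A. Gir\~ao, Z. Hunter and Y. Wigderson, Blowups of triangle-free graphs, preprint (2024).

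\bibitem{KLM} Z. Kelley, S. Lovett and R. Meka, Explicit separations between randomized and deterministic number-on-forehead communication, \emph{Proc. 56th ACM STOC} (2024).

\bibitem{KM} Z. Kelley and R. Meka, Strong bounds for 3-progressions, \emph{Proc. 64th IEEE FOCS} (2023).

\bibitem{KST} T. K\H{o}v\'ari, V. T. S\'os and P. Tur\'an, On a problem of K. Zarankiewicz, \emph{Colloq. Math.} \textbf{3} (1954), 50--57.

\bibitem{MP} E. Mulrenin and C. Pohoata, On some off-diagonal hypergraph Ramsey problems, arXiv:2611.32594.

\bibitem{N} V. Nikiforov, Graphs with many $r$-cliques have large complete $r$-partite subgraphs, \emph{Bull. London Math. Soc.} \textbf{40} (2008), 23--25.

\bibitem{S} W. Sawin, An improved lower bound for multicolor Ramsey numbers and a problem of Erd\H{o}s, \emph{J. Combin. Theory Ser. A} \textbf{188} (2022), 105579.

\end{thebibliography}
\end{document}
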